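\documentclass[final,1p,times]{elsarticle}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newproof{pf}{Proof}

\newcommand{\T}{\mathsf{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\begin{frontmatter}

\title{Skew-symmetric Association Schemes and the Schemes Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An antisymmetric $m$-scheme is the analogue, for tuples of length up to $m$, of a skew-symmetric association scheme. The Schemes Conjecture of Ivanyos, Karpinski and Saxena says that a homogeneous antisymmetric $m$-scheme contains a matching once $m$ exceeds an absolute constant. For schemes on $n$ points, the previous general bounds on $m$ are constant multiples of $\log n$. We prove that $(24+o(1))\ln n/\ln\ln n$ levels suffice. As a consequence, under the generalized Riemann hypothesis, a polynomial of degree $n$ over $\mathrm{GF}(q)$ can be factored deterministically in time polynomial in $n^{\log n/\log\log n}$ and $\log q$. The proof combines a bound on the multiplicities of primitive schemes having few classes with an entropy argument.
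\end{abstract}

\end{frontmatter}

\section{Introduction}
\noindent
Let $X$ be a set of $n$ points. A partition $R_0,\dots,R_d$ of $X\times X$ is a {\em $d$-class association scheme} if $R_0$ is the diagonal, the transpose of each $R_i$ is again one of the relations, and the number of $z$ with $(x,z)\in R_i$ and $(z,y)\in R_j$ depends only on $i$, $j$ and the relation containing $(x,y)$. We do not assume commutativity. The scheme is {\em skew-symmetric} if $R_i^{\T}\ne R_i$ for all $i\neq0$. It is {\em primitive} if $R_0$ and $X\times X$ are the only equivalence relations that are unions of the $R_i$. See \cite{BaI84} for background.

These notions extend to longer tuples. Let $X^{(j)}$ be the set of $j$-tuples of distinct points, and let $\pi_i$ delete the $i$-th coordinate. Following \cite{IKS}, an {\em $m$-scheme} $\Pi$ on $X$ consists of a partition of $X^{(j)}$ into {\em colors} for each {\em level} $j=1,\dots,m$, such that the following hold for every color $P$ of level $j\ge2$:
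\begin{enumerate}
\item $\pi_i(P)$ is a color, for $1\le i\le j$;
\item all fibers of the map $\pi_i:P\to\pi_i(P)$ have the same size;
\item the image $P^\sigma$ of $P$ under any permutation $\sigma$ of the coordinates is a color.
\end{enumerate}
The scheme is {\em homogeneous} if $X$ is a single color, and {\em antisymmetric} if $P^\sigma\ne P$ for every color $P$ and every $\sigma\ne1$. If $\Pi$ has both properties and $m\ge3$, then the colors of level 2, together with the diagonal, form a skew-symmetric association scheme. A color $P$ is a {\em matching} if
\[
\pi_i(P)=\pi_{i'}(P)\quad\mbox{and}\quad |\pi_i(P)|=|P|\qquad\mbox{for some } i\ne i'.
\]
At level 2 of a homogeneous scheme, a matching is a relation of valency 1. In \cite{AIKS} several coordinates may be deleted at once. That definition admits more matchings, so our theorem holds for it as well.

Skew-symmetric schemes with few classes are restricted by their parameters. Those with two classes are the doubly regular tournaments. For four classes, Song \cite{Song96} and Ma and Wang \cite{MaW11} studied the possible character tables and intersection numbers. We ask what happens when the same regularity and lack of symmetry are required of longer tuples.

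\paragraph*{Question 1} How large can $m$ be, if a homogeneous antisymmetric $m$-scheme on $n\ge 2$ points has no matching?\\[-5pt]

Ivanyos, Karpinski and Saxena \cite{IKS} conjectured that $m$ is bounded by an absolute constant. This is the {\em Schemes Conjecture}. It is motivated by the following theorem, in which GRH stands for the generalized Riemann hypothesis.

\begin{thm}[\cite{IKS,AIKS}]\label{t:IKS}
Assume GRH. There is a deterministic algorithm with the following property. Given $m\ge2$ and a polynomial of degree $n\ge m$ with $n$ distinct roots in $\mathrm{GF}(q)$, it runs in time polynomial in $n^m$ and $\log q$, and it finds a proper factor unless the roots carry a homogeneous antisymmetric $m$-scheme without matchings.
\end{thm}

We do not settle the conjecture. Our main result gives a bound that is $o(\log n)$.

\begin{thm}\label{t:main}
If a homogeneous antisymmetric $m$-scheme on $n$ points has no matching, then
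\[
m\le (24+o(1))\,\frac{\ln n}{\ln\ln n}\qquad (n\to\infty).
\]
\end{thm}

\begin{cor}\label{c:factor}
Assume GRH. A polynomial of degree $n\ge3$ over $\mathrm{GF}(q)$ can be factored deterministically in time polynomial in $n^{\ln n/\ln\ln n}$ and $\log q$.
\end{cor}

Section~\ref{s:cells} introduces the cells obtained by fixing points. The aim is to find, for any large $K$, a cell that is smaller than $X$ by a factor of $K$ for each point fixed. Suppose that there is none. In Section~\ref{s:prim} we show that many cells then carry primitive skew-symmetric schemes with large multiplicities. In Section~\ref{s:stable} we find such a cell whose relations are hardly refined when further random points are fixed. In Section~\ref{s:match} we show that, in this cell, the color of a triple can almost always be predicted from its three pairs. This is impossible on monochromatic directed triangles, and the theorem follows. Section~\ref{s:remark} contains some remarks.

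We end the introduction with the history of Question 1. The bound $\log_2n+O(1)$ in \cite{IKS} comes from repeated halving. It is the combinatorial form of Evdokimov's factoring algorithm of 1994 \cite{Evd94}, which under GRH takes time polynomial in $n^{\log n}$ and $\log q$. The constant factor was lowered to $2/3$ (see \cite{AIKS}) and then to $2/\log_2 12$ \cite{Aro13,Guo17}. The conjecture holds for the orbit schemes of permutation groups \cite{IKS}, and Guo \cite{Guo20} used additive combinatorics to obtain a bound $o(\log n)$ for linear $m$-schemes. We know of no earlier bound $o(\log n)$ for general $m$-schemes.

\section{Types and Cells}\label{s:cells}
\noindent
Let $\Pi$ be an $m$-scheme on $X$. From now on a tuple may have repeated entries, and its length is at most $m$. The {\em type} $\tau(U)$ of a tuple $U$ records which entries are equal, together with the color of the tuple of distinct entries, taken in order of first occurrence. Concatenation is written with commas. The axioms give two rules.

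\begin{itemize}
\item[(T1)] The type of $U$ determines the type of any tuple obtained from $U$ by a fixed pattern of deleting, repeating and permuting entries.
\item[(T2)] If $\tau(U)=\tau(U')$, then for each type $\theta$ the number of tuples $W$ with $\tau(U,W)=\theta$ equals the number with $\tau(U',W)=\theta$.
\end{itemize}
If $W$ is one new point, (T2) is the second axiom. The general case follows by induction on the length of $W$.

For a tuple $C$, the {\em cells over $C$} are the classes of the partition of $X$ by the value of $\tau(C,x)$. Each entry of $C$ forms a cell by itself. The following facts go back to \cite{IKS}, and the last one to R\'onyai \cite{Ron88}.

\begin{lemma}\label{l:basic}
Let $\Pi$ be antisymmetric and without matchings. Let $C$ have length $c\le m-2$, and let $\Omega$ be a cell over $C$ with $|\Omega|\ge2$.
\begin{enumerate}
\item The types $\tau(C,U)$, for $U\in\Omega^{(j)}$, define a homogeneous antisymmetric $(m-c)$-scheme on $\Omega$ without matchings.
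\item For $x\in\Omega$, the set $\Omega\setminus\{x\}$ is a union of at least two cells over $(C,x)$, each having at least two points.
\item Every prime divisor of $|\Omega|$ exceeds $m-c$.
\end{enumerate}
\end{lemma}
\begin{pf}
(i) We may assume that the entries of $C$ are distinct. None of them lies in $\Omega$. The axioms and antisymmetry follow from (T1) and (T2). Suppose that a color $P$ on $\Omega$ is a matching for the coordinates $i,i'$. Let $\tilde P$ be the color of $\Pi$ containing the tuples $(C,U)$ with $U\in P$. The colors $\pi_{c+i}(\tilde P)$ and $\pi_{c+i'}(\tilde P)$ meet, so they are equal. The fibers of $\pi_{c+i}$ on $\tilde P$ have size 1. Thus $\tilde P$ is a matching, a contradiction.

(ii) These cells correspond to the colors of level 2 on $\Omega$, and their sizes are the valencies. Each color differs from its transpose, and a color of valency 1 would be a matching.

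(iii) Put $N=|\Omega|$, and suppose that a prime $\ell\le m-c$ divides $N$. The symmetric group of degree $\ell$ acts freely on the colors of level $\ell$ on $\Omega$, and each color has size divisible by $N$. Hence $\ell!\,N$ divides $N(N-1)\cdots(N-\ell+1)$. But $\ell$ divides none of $N-1,\dots,N-\ell+1$. \hfill $\Box$
\end{pf}

By (ii), fixing one point produces a cell of less than half the size. Theorem~\ref{t:main} will follow from a much stronger statement of the same kind.

\begin{prop}\label{p:shrink}
There is a constant $K_0$ such that the following holds for every integer $K\ge K_0$. Let $\Pi$ be a homogeneous antisymmetric $m$-scheme without matchings on $n$ points, where
\[
m\ge 2K^{20},\qquad \ln n\ge K^{24}.
\]
Then there are a tuple $C$ of length $c$, with $1\le c\le K^{20}$, and a cell $\Omega$ over $C$ such that $2\le|\Omega|<n/K^{c}$.
\end{prop}

The proof is by contradiction and ends in Section~\ref{s:match}. Until then $K$ is sufficiently large, $\Pi$ is as in the proposition, and
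\[
t=K^{20},\qquad s=K^{10},\qquad T=K^{t+1},\qquad \delta=T^{-8},\qquad \eta=\tfrac18K^{-9}.
\]
We assume that the conclusion fails:
\begin{equation}\label{e:H}
|\Omega|\ge n/K^c\quad\mbox{for every cell $\Omega$ with $|\Omega|\ge 2$ over a tuple of length $c\le t$.}
\end{equation}
No tuple below has length greater than $t+s+4$, which is less than $m$.

\begin{lemma}\label{l:count}
There are at most $K^{c+1}$ cells over a tuple of length $c\le t$.
\end{lemma}
\begin{pf}
By (\ref{e:H}), at most $K^c$ cells have two or more points. It remains to count the one-point cells. There are none when $c=0$.

Let $C$ have length $c-1$, let $y\in X$, and let $\Omega$ be a cell over $C$ with $|\Omega|\ge2$. We claim that $\Omega$ contains at most one one-point cell over $(C,y)$. Suppose that $\{z\}$ and $\{z'\}$ are two of them. For each pair $(z_1,z_2)$ with $\tau(C,z_1,z_2)=\tau(C,z,z')$, there is a point $u$ such that
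\[
\tau(C,u,z_1,z_2)=\tau(C,y,z,z').
\]
By (T2), $u$ determines $z_1$ and $z_2$. So there are at most $n$ such pairs. On the other hand, their number is $|\Omega|$ times the size of the cell of $z'$ over $(C,z)$. By Lemma~\ref{l:basic}(ii) and (\ref{e:H}), this is at least $n^2/K^{2t}>n$. The claim follows.

By induction, there are at most $1+K+\dots+K^{c-1}\le K^c$ one-point cells over a tuple of length $c$. \hfill $\Box$
\end{pf}

We shall use Shannon entropy $H$, with natural logarithms. Besides the chain rule and the fact that conditioning does not increase entropy, we need two elementary estimates.
\begin{itemize}
\item[(E1)] If $H(A\mid B)\le\varepsilon$, then there is a function $g$ with $\Pr(A\ne g(B))\le\varepsilon$.
\item[(E2)] For probability vectors $p$ and $p'$, we have $|H(p)-H(p')|\le\sum_i|p_i-p_i'|^{1/2}$.
\end{itemize}
For (E1), guess a most likely value and use $1-\max_i p_i\le-\ln\max_i p_i\le H(p)$. For (E2), note that $\phi(a)=-a\ln a$ is concave and vanishes at 0 and 1. Its change over an interval of length $\varepsilon$ is therefore at most $\max\{\phi(\varepsilon),\phi(1-\varepsilon)\}\le\sqrt\varepsilon$ in absolute value.

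\section{Primitivity and Multiplicities}\label{s:prim}
\noindent
Let $\Omega$ be a cell with at least two points over a tuple $C$ of length $c\le t$. We call $\Omega$ {\em dense} if, for $x\in\Omega$, every cell over $(C,x)$ in $\Omega\setminus\{x\}$ has at least $|\Omega|/K^3$ points. By Lemma~\ref{l:basic}(ii) and (\ref{e:H}), $X$ is a dense cell over the empty tuple.

The types $\tau(C,x,y)$ of pairs in a dense cell form a skew-symmetric association scheme with fewer than $K^3$ classes. Its adjacency algebra $\mathfrak A$ consists of the real matrices whose $(x,y)$-entry depends only on $\tau(C,x,y)$. The next proof uses the polynomial argument behind the absolute bound of Delsarte, Goethals and Seidel \cite{DGS77}.

\begin{lemma}\label{l:mult}
The association scheme on a dense cell $\Omega$ is primitive. If $M\in\mathfrak A$ is symmetric and has zero row sums, then each nonzero eigenvalue of $M$ has multiplicity at least $\delta^{-2}$.
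\end{lemma}
\begin{pf}
Put $N=|\Omega|$. If a union of relations is an equivalence relation, then its classes have a common size $b$. Suppose that $1<b<N$. By Lemma~\ref{l:basic}(iii), $N/b>m-c\ge K^3$. Removing $x$ from its class leaves a nonempty union of cells over $(C,x)$ with fewer than $N/K^3$ points. This contradicts density, so the scheme is primitive.

Let $E$ be the orthogonal projection onto the eigenspace of a nonzero eigenvalue of $M$, and let $f$ be its rank. Then $E$ is a polynomial in $M$. It lies in $\mathfrak A$, has constant diagonal, and has zero row sums. Columns $x$ and $y$ of $E$ are equal exactly when $E_{xy}=E_{xx}$. This is an equivalence relation and a union of relations of the scheme. It is not $\Omega\times\Omega$, since $E\neq0$ has zero row sums. By primitivity, no off-diagonal entry of $E$ equals the diagonal entry.

Let $v_1,\dots,v_d$ be the distinct off-diagonal entries, so that $d<K^3$, and let $J$ be the all-one matrix. The entrywise product of the matrices $E-v_iJ$ is a nonzero multiple of the identity. Each factor has rank at most $f+1$, so $N\le(f+1)^d$. Since $N\ge n/K^t\ge\sqrt n$, we obtain
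\[
f+1\ge \exp(K^{21}/2).
\]
As $\delta^{-2}=\exp\bigl(16(K^{20}+1)\ln K\bigr)$, it follows that $f\ge\delta^{-2}$. \hfill $\Box$
\end{pf}

Large multiplicities force equidistribution, as in the work of Sarnak and Xue \cite{SX91} and Gowers \cite{Gow08} on groups. Random points and tuples will be uniform and independent. The {\em density} of $S\subseteq\Omega$ is $|S|/|\Omega|$.

\begin{lemma}\label{l:mix}
Let $\Omega$ be a dense cell over $C$, and let $S\subseteq\Omega$ be any subset, of density $\sigma$. Let $x$ be random in $\Omega$, and let $U$ be random in a product of at most $s+2$ sets, each equal to $X$ or $\Omega$. If an event $A$ is determined by $\tau(C,x,U)$, then
\[
\E_U\,\bigl|\Pr\nolimits_x(A,\ x\in S)-\sigma\Pr\nolimits_x(A)\bigr|\le\delta .
\]
\end{lemma}
\begin{pf}
Put $N=|\Omega|$. For each $U$, let $v_U\in\mathbb R^\Omega$ be the indicator of $A$, as a function of $x$, minus its mean. The mean depends only on $\tau(C,U)$, so $v_U(x)$ depends only on $\tau(C,x,U)$. By (T2), the matrix $M=\E_U\,v_Uv_U^{\T}$ lies in $\mathfrak A$. It is positive semidefinite, has zero row sums, and has trace at most $N$. By Lemma~\ref{l:mult}, its eigenvalues are at most $\delta^2N$. Hence
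\[
\E_U\,(v_U^{\T}1_S)^2=1_S^{\T}M1_S\le\delta^2N^2.
\]
The expression inside the absolute value is $v_U^{\T}1_S/N$. The Cauchy--Schwarz inequality completes the proof. \hfill $\Box$
\end{pf}

From here on $W$ denotes a random element of $X^s$. It is always drawn from the whole of $X$, whichever cell is being considered. For a nonempty set $S\subseteq X$, define
\[
\Psi_C(S)=H\bigl(\tau(C,x,W)\mid W\bigr),\qquad\mbox{where $x$ is random in $S$}.
\]
This is the mean entropy of the partition of $S$ induced by the cells over $(C,W)$.

\begin{cor}\label{c:mix}
Let $\Omega$ be a dense cell over a tuple $C$ of length $c\le t-s$.
\begin{enumerate}
\item Let $x,y,z$ be random in $\Omega$, and let $A$ be an event determined by $\tau(C,x,y,z,W)$. For any subsets $S_1,S_2,S_3\subseteq\Omega$, of densities $\sigma_1,\sigma_2,\sigma_3$,
\[
\bigl|\Pr(A,\ x\in S_1,\ y\in S_2,\ z\in S_3)-\sigma_1\sigma_2\sigma_3\Pr(A)\bigr|\le3\delta .
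\]
\item If $S\subseteq\Omega$ has density $\sigma>0$, then $\Psi_C(S)\ge\Psi_C(\Omega)-T^{-3}\sigma^{-1/2}$.
\end{enumerate}
\end{cor}
\begin{pf}
(i) In the expectation of $1_A1_{S_1}(x)1_{S_2}(y)1_{S_3}(z)$, replace the last three factors by their means, one at a time. By Lemma~\ref{l:mix}, each replacement changes the expectation by at most $\delta$.

(ii) By Lemma~\ref{l:count}, we can label the cells over $(C,W)$ with distinct numbers from $1,\dots,T$, so that the label of the cell of $x$ depends only on $\tau(C,x,W)$. Let $p_i$ and $p'_i$ be the proportions of $\Omega$ and of $S$ that have label $i$. Lemma~\ref{l:mix} gives $\E_W|p_i-p_i'|\le\delta/\sigma$. By (E2) and concavity of the square root, the mean entropies differ by at most $T(\delta/\sigma)^{1/2}=T^{-3}\sigma^{-1/2}$. \hfill $\Box$
\end{pf}

\section{Stability}\label{s:stable}
\noindent
We first bound $\Psi_C(\Omega)$ by a quantity that does not grow with the length of $C$.

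\begin{lemma}\label{l:bound}
If $\Omega$ is a dense cell over a tuple $C$ of length $c\le t/3$, then $\Psi_C(\Omega)\le3s\ln K$.
\end{lemma}
\begin{pf}
Put $r=\lceil t/(2s)\rceil$, so that $c+rs\le t$. Let $W_1,\dots,W_r$ be independent copies of $W$, and let $x$ be random in $\Omega$. Lemma~\ref{l:count} and the chain rule give
\begin{align*}
\ln T&\ge H\bigl(\tau(C,x,W_1,\dots,W_r)\mid W_1,\dots,W_r\bigr)\\
&\ge\sum_{j=1}^r H\bigl(\tau(C,x,W_j)\mid \tau(C,x,W_1,\dots,W_{j-1}),\,W_1,\dots,W_j\bigr).
\end{align*}
Fix $W_1,\dots,W_{j-1}$. The $j$-th term then becomes $\sum_S\sigma_S\Psi_C(S)$, where $S$ runs over the cells over $(C,W_1,\dots,W_{j-1})$ in $\Omega$, and $\sigma_S$ is the density of $S$. There are at most $T$ such cells. By Corollary~\ref{c:mix}(ii), this sum is at least
\[
\Psi_C(\Omega)-T^{-3}\sum_S\sigma_S^{1/2}\ge\Psi_C(\Omega)-T^{-2}.
\]
Therefore $\Psi_C(\Omega)\le (t+1)(\ln K)/r+T^{-2}\le3s\ln K$. \hfill $\Box$
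\end{pf}

We call a dense cell $\Omega$ over $C$ {\em stable} if, for every $y\in\Omega$ and every cell $\Omega'\subseteq\Omega\setminus\{y\}$ over $(C,y)$,
\begin{equation}\label{e:stable}
H\bigl(\tau(C,y,x,W)\mid\tau(C,x,W),\,W\bigr)\le\eta,\qquad\mbox{where $x$ is random in $\Omega'$}.
\end{equation}
We find a stable cell by an entropy increment, a device familiar from Tao's proof of the regularity lemma \cite{Tao06}.

\begin{lemma}\label{l:stable}
There is a stable cell over a tuple of length at most $t/3$.
\end{lemma}
\begin{pf}
Suppose not, and put $I=\lfloor t/3\rfloor$. We construct cells $X=\Omega_0\supset\Omega_1\supset\dots\supset\Omega_I$, where $\Omega_i$ is a cell over a tuple $C_i$ of length $i$. At each step, $C_{i+1}=(C_i,y)$ for some $y\in\Omega_i$, and $\Omega_{i+1}\subseteq\Omega_i\setminus\{y\}$.
\begin{itemize}
\item If $\Omega_i$ is not dense, choose $y$ and $\Omega_{i+1}$ so that $|\Omega_{i+1}|<|\Omega_i|/K^3$.
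\item If $\Omega_i$ is dense, choose $y$ and $\Omega_{i+1}$ so that (\ref{e:stable}) fails.
\end{itemize}
By Lemma~\ref{l:basic}(ii), every $\Omega_i$ has at least two points.

Let $b$ be the number of steps of the first kind. Then $|\Omega_I|\le n/K^{3b}$, so (\ref{e:H}) gives $3b\le I$. Consequently there are at least $I-2b-1\ge I/3-1$ indices $i<I$ for which both $\Omega_i$ and $\Omega_{i+1}$ are dense.

Write $\psi_i=\Psi_{C_i}(\Omega_i)$. Suppose that $\Omega_i$ is dense and $j>i$. By (\ref{e:H}), $\Omega_j$ has density at least $1/T$ in $\Omega_i$. Since $\tau(C_j,x,W)$ determines $\tau(C_i,x,W)$, Corollary~\ref{c:mix}(ii) yields
\[
\psi_j\ge\Psi_{C_i}(\Omega_j)\ge\psi_i-T^{-2}.
\]
For $j=i+1$, the chain rule and the failure of (\ref{e:stable}) improve this to
\[
\psi_{i+1}\ge\Psi_{C_i}(\Omega_{i+1})+\eta\ge\psi_i+\eta-T^{-2}.
\]
Apply these inequalities to each dense cell in the sequence and the next dense cell after it. If $\Omega_j$ is the last dense cell, we get
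\[
\psi_j\ge(I/3-1)\eta-IT^{-2}\ge \frac{t\eta}{10}=\frac{K^{11}}{80}.
\]
This exceeds $3s\ln K=3K^{10}\ln K$, contrary to Lemma~\ref{l:bound}. \hfill $\Box$
\end{pf}

\begin{cor}\label{c:pairs}
Let $\Omega$ be a stable cell over $C$, and let $x,y$ be random in $\Omega$. There is a function $g_2$ such that, with probability at least $1-\eta$,
\[
\tau(x,y,W)=g_2\bigl(\tau(C,x,y),\,\tau(C,x,W),\,\tau(C,y,W)\bigr).
\]
\end{cor}
\begin{pf}
Average (\ref{e:stable}) over $y$ and over the cell of $x$ over $(C,y)$. The case $x=y$ contributes zero. We obtain
\[
H\bigl(\tau(C,y,x,W)\mid\tau(C,x,y),\,\tau(C,x,W),\,y,\,W\bigr)\le\eta .
\]
By (T2), the distribution of $\tau(C,y,x,W)$ given $y$ and $W$ depends only on $\tau(C,y,W)$. Also, $\tau(C,x,y)$ and $\tau(C,x,W)$ are functions of $\tau(C,y,x,W)$. We may therefore replace the conditions $y,W$ by $\tau(C,y,W)$ without changing the entropy. Now apply (E1) and (T1). \hfill $\Box$
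\end{pf}

\section{Matchings}\label{s:match}
\noindent
By Lemma~\ref{l:count}, the entropy of the type of a random tuple grows at most quadratically with its length. The number of triples in the tuple grows cubically. So a single triple carries very little information of its own.

\begin{lemma}\label{l:triples}
Let $x,y,z$ be random in $X$. There is a function $g_3$ such that, with probability at least $1-\eta$,
\begin{equation}\label{e:g3}
\tau(x,y,z)=g_3\bigl(\tau(x,y,W),\,\tau(y,z,W),\,\tau(z,x,W)\bigr).
\end{equation}
\end{lemma}
\begin{pf}
Let $h$ be the entropy of $\tau(x,y,z)$ conditional on the three arguments of $g_3$. Put $r=s+3$, and let $x_1,\dots,x_r$ be random in $X$. Revealing the points one at a time and using Lemma~\ref{l:count}, we have
\[
H\bigl(\tau(x_1,\dots,x_r)\bigr)\le\sum_{c=0}^{r-1}(c+1)\ln K=\binom{r+1}{2}\ln K .
\]
Now reveal instead the types $\tau(x_i,x_j,x_k)$, $i<j<k$, in any order. Given one of these triples, call its entries $x,y,z$ and the other $s$ entries $W$. Every other triple omits one of the three positions of $x,y,z$. Its type is thus determined by $\tau(x,y,W)$, $\tau(y,z,W)$ and $\tau(z,x,W)$. Hence each triple contributes at least $h$ in the chain rule, and
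\[
h\le\frac{\binom{r+1}{2}}{\binom r3}\ln K=\frac{3(s+4)}{(s+1)(s+2)}\ln K\le\frac{4\ln K}{s}\le\eta .
\]
The lemma follows from (E1). \hfill $\Box$
\end{pf}

\paragraph*{Proof of Proposition~\ref{p:shrink}}
Let $\Omega$ be the stable cell over $C$ given by Lemma~\ref{l:stable}, and let $x,y,z$ be random in $\Omega$. We first show that $\tau(x,y,z)$ can be predicted with small error, and then that antisymmetry forbids this.

The failure of (\ref{e:g3}) is an event determined by $\tau(x,y,z,W)$. Apply Corollary~\ref{c:mix}(i) to the dense cell $X$ over the empty tuple, with $S_1=S_2=S_3=\Omega$. Since $|\Omega|\ge n/T$, equation (\ref{e:g3}) fails for our points $x,y,z\in\Omega$ with probability at most $\eta+3\delta T^3$.

Next use Corollary~\ref{c:pairs} to predict each of the three arguments of $g_3$. This gives a prediction of $\tau(x,y,z)$ from
\[
P=\bigl(\tau(C,x,y),\,\tau(C,y,z),\,\tau(C,z,x)\bigr)
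\]
and the types $\tau(C,x,W)$, $\tau(C,y,W)$, $\tau(C,z,W)$. The probability that it is wrong is at most
\begin{equation}\label{e:upper}
4\eta+3\delta T^3=\tfrac12K^{-9}+3T^{-5}.
\end{equation}
Fix a value of $W$ for which this bound holds. The prediction now depends only on $P$ and on the cells of $x$, $y$ and $z$ over $(C,W)$.

Let $R$ be the type $\tau(C,u,v)$ of some pair of distinct points of $\Omega$. Let $p$ be the valency of this relation divided by $|\Omega|$. Since $\Omega$ is dense, $p\ge K^{-3}$. Let $A$ be the event $P=(R,R,R)$, and put $\rho=\Pr(A)$. For fixed $z$, apply Lemma~\ref{l:mix} with $U=y$, the event $\tau(C,x,y)=R$, and $S=\{x:\tau(C,z,x)=R\}$. It shows that $\Pr_x\bigl(\tau(C,x,y)=\tau(C,z,x)=R\bigr)$ differs from $p^2$ by at most $\delta$ on average over $y$. As $\tau(C,y,z)=R$ has probability $p$, we get
\[
\rho\ge p^3-\delta\ge K^{-9}-\delta .
\]

On $A$, the points $x,y,z$ are distinct. By antisymmetry at level 3, the three cyclic shifts of $(x,y,z)$ have three different types. Cyclic shifts preserve $A$ and the uniform distribution. Hence
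\[
\Pr\bigl(A,\ \tau(x,y,z)=\theta\bigr)\le\rho/3\qquad\mbox{for every type $\theta$}.
\]
Let $S_1,S_2,S_3\subseteq\Omega$ be cells over $(C,W)$, of densities $\sigma_1,\sigma_2,\sigma_3$. On the part of $A$ where $(x,y,z)\in S_1\times S_2\times S_3$, the prediction is a single type $\theta$. By Corollary~\ref{c:mix}(i), applied to $\Omega$, the probability of lying in this part and being predicted correctly is at most $\sigma_1\sigma_2\sigma_3\,\rho/3+3\delta$. There are at most $T^3$ choices of $S_1,S_2,S_3$. Summing over them, we find that the prediction is wrong with probability at least
\[
\tfrac23\rho-3\delta T^3\ge\tfrac23K^{-9}-4T^{-5}.
\]
This is larger than (\ref{e:upper}). Thus (\ref{e:H}) is false, and the proposition is proved. \hfill $\Box$

\paragraph*{Proof of Theorem~\ref{t:main}}
Let $K\ge K_0$ be an integer. We claim that
\begin{equation}\label{e:final}
m<\frac{\ln n}{\ln K}+2K^{20}+2K^{24}+2 .
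\end{equation}
Suppose otherwise. As long as the current scheme has at least $\exp(K^{24})$ points, apply Proposition~\ref{p:shrink} and pass to the resulting cell by Lemma~\ref{l:basic}(i). When $c$ levels have been used in total, the cell has between 2 and $n/K^c$ points. So $c\le\ln n/\ln K$ throughout, and enough levels remain for each application.

We arrive at a homogeneous antisymmetric scheme without matchings that has fewer than $\exp(K^{24})$ points and at least $2K^{24}+2$ levels. Now apply Lemma~\ref{l:basic}(ii) and (i) a further $2K^{24}$ times. Each application uses one level and more than halves the number of points, while leaving at least two. This is impossible, and (\ref{e:final}) follows.

For large $n$, take $K=\lfloor(\ln n)^{1/24}/\ln\ln n\rfloor$. Then $\ln K=(1/24-o(1))\ln\ln n$ and $K^{24}=o(\ln n/\ln\ln n)$. Substituting in (\ref{e:final}) proves the theorem. \hfill $\Box$

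\paragraph*{Proof of Corollary~\ref{c:factor}}
Berlekamp \cite{Ber70} reduces factoring, in deterministic polynomial time, to splitting polynomials of degree $n'\le n$ that have $n'$ distinct roots in the prime field. When $n'$ is below a suitable constant, use Evdokimov's algorithm \cite{Evd94}. Otherwise apply Theorem~\ref{t:IKS} with $m=\lceil25\ln n'/\ln\ln n'\rceil$. By Theorem~\ref{t:main}, it finds a proper factor. Repeat on the factors. \hfill $\Box$

\section{Concluding Remarks}\label{s:remark}

\paragraph{Remark 1} We have not tried to optimize the constant 24. The improvement over the earlier bounds is asymptotic, and (\ref{e:final}) is better than they are only for very large $n$. Theorem~\ref{t:main} and Proposition~\ref{p:shrink} are unconditional. GRH enters only in Corollary~\ref{c:factor}.

\paragraph{Remark 2} Antisymmetry is used in three ways. At level 2 it gives the halving step. At prime levels it makes the scheme on a dense cell primitive. At level 3 it gives the final contradiction. No parameters of the individual skew-symmetric schemes are computed, which is why the argument covers every number of classes up to a power of $\ln n$ at once.

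\paragraph{Remark 3} One obstacle to a better bound is the inequality $N\le(f+1)^d$ in Lemma~\ref{l:mult}, which is useless once $d$ exceeds $\ln N$. That inequality makes no use of the fact that all valencies are large. This suggests a question about association schemes alone.

\paragraph*{Question 2} Is there a constant $a$ such that, for all large $K$ and $n$, every primitive skew-symmetric association scheme on $n$ points whose nontrivial valencies are at least $n/K$ has all nontrivial multiplicities at least $n^{1/(\ln K)^a}$?

\end{document}
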